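\documentclass{article}
\usepackage{amsmath,amssymb}

\begin{document}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Ric{\operatorname{Ric}}
\def\Div{\operatorname{div}}
\def\Hess{\operatorname{Hess}}

\title{Complete Ricci-Flat Lorentzian Manifolds with Special Holonomy
Groups and the Ehlers--Kundt Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The connected holonomy groups of Lorentzian manifolds have been classified.
Call such a group {\it special\/} if it preserves a null line but no proper
nondegenerate subspace. The special groups were divided into four types
in~[1]. Their orthogonal parts are Riemannian holonomy groups~[2], and all
the resulting candidates were realized locally in~[3]. Baza\u\i{}kin~[4]
realized most of them by globally hyperbolic manifolds. No field equations
are imposed in~[4], and geodesic completeness is not studied there.

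The special holonomy groups of {\it Ricci-flat\/} metrics were found by
Galaev~[5]. It is natural to ask which of them belong to geodesically
complete Ricci-flat manifolds. Already for the smallest group, $\R^2$ in
dimension four, completeness is the subject of an old problem. The
corresponding metrics are the {\it pp-waves}
$$
g=2\,d\eta\,(d\xi+h(x,\eta)\,d\eta)+|dx|^2,
\qquad x\in\R^2,\quad \xi,\eta\in\R. \eqno{(1)}
$$
The metric (1) is Ricci-flat exactly when $h$ is harmonic in $x$. It is
complete exactly when all solutions of $d^2x/d\eta^2=\nabla h(x,\eta)$ exist
for all $\eta$. If $h$ is a polynomial of degree at most two in $x$, then (1)
is called a {\it plane wave}, and it is complete. We use the same terms for
$x\in\R^n$.

In 1962 Ehlers and Kundt~[6] conjectured that the plane waves are the only
complete Ricci-flat pp-waves in dimension four. The strongest result known to
us is that of Flores and S\'anchez~[7], who proved the conjecture for $h$
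polynomially bounded in $x$, locally uniformly in $\eta$. Without a growth
condition the problem was left open even for $h$ independent of $\eta$. For
such $h$ the conjecture holds if the metric is strongly causal~[8]. Its
analogue for compact manifolds is also true~[9].

We answer the holonomy question and disprove the conjecture.

\vskip0.2cm

{\bf Theorem}. {\it {\rm (a)} Let a special group $G$ be the restricted
holonomy group of a Ricci-flat Lorentzian manifold of dimension $n+2$. Then
$G$ is the holonomy group of a geodesically complete Ricci-flat metric on
$\R^{n+2}$ which is not a plane wave.

{\rm (b)} There is a nonpolynomial harmonic function $h(x)$ on $\R^2$ for
which the metric {\rm (1)} is geodesically complete. Such functions form a
residual subset of the space of harmonic functions. Thus the Ehlers--Kundt
conjecture is false, even for analytic metrics independent of $\eta$.}

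\vskip0.2cm

In dimension four, (a) also yields complete vacuum metrics with the
four-parameter holonomy group of Kerr and Goldberg~[10].

Our starting point is the idea of~[4]. There a $1$-form $A$ is inserted in
the metric so that $dA$ contributes to the orthogonal part of the holonomy.
The coefficient of $d\eta^2$ is made linear in $\xi$, with a slope determined
by $dA$, and its remaining summand $h$ is chosen generically. We let the
Einstein equations dictate the slope, and take for $dA$ forms with linear
coefficients, as in~[3,\,5]. Then $h$ is still free up to a harmonic
function. The new point is that a generic choice of this function makes the
metric complete.

Section~2 contains the construction of the metrics, and Section~3 the proof
of their completeness. Part (b) is proved in Section~4. In Section~5 we show
that a counterexample to the conjecture is never strongly causal.

\section{Construction of Ricci-Flat Metrics with Special Holonomy Groups}

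Ricci-flat metrics in dimension at most three are flat, so we assume that
$n\geq2$. Repeated coordinate indices are summed from $1$ to $n$.

Let $p,e_1,\dots,e_n,q$ be an isotropic basis of Minkowski space: the $e_i$
are orthonormal, and $p,q$ are null vectors orthogonal to them with
$g(p,q)=1$. An element of ${\bf so}(n+1,1)$ preserving $\R p$ acts by
$$
p\mapsto\alpha p,\qquad e\mapsto Be+\langle X,e\rangle p\quad(e\in\R^n),
$$
and is denoted by $(\alpha,B,X)$. We call $\alpha\in\R$ its scalar part and
$B\in{\bf so}(n)$ its orthogonal part. The elements $(0,0,X)$ form an ideal
${\cal N}$. By~[1], the Lie algebra ${\bf g}$ of a special group, with
orthogonal part ${\bf h}\subset{\bf so}(n)$, is of one of four types.
Types 1 and~2 are
$$
{\bf g}^{1,{\bf h}}=(\R\oplus{\bf h})\ltimes{\cal N},\qquad
{\bf g}^{2,{\bf h}}={\bf h}\ltimes{\cal N}.
$$
In Type 3 we have $\alpha=\phi(B)$ for a nonzero linear function $\phi$
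vanishing on $[{\bf h},{\bf h}]$. Of Type~4 we only need to know that
$\alpha=0$ and that ${\bf h}$ has nonzero center.

On $\R^{n+2}$ consider the metrics
$$
g=2\,d\eta\,(d\xi+f\,d\eta+2A)+|dx|^2,\qquad
f=\xi\,a(x,\eta)+h(x,\eta), \eqno{(2)}
$$
where $A=A_i(x,\eta)\,dx_i$ and all coefficients are smooth. Put
$F_{ij}=\partial_iA_j-\partial_jA_i$. Gradients, Hessians, divergences and
Laplacians are taken in $x$.

Let ${\cal H}$ be the Fr\'echet space of smooth functions $u(x,\eta)$
harmonic in $x$, with the topology of locally uniform convergence of all
derivatives. For $u\in{\cal H}$, let $g_u$ be the metric (2) with $h$
replaced by $h+u$.

\vskip0.2cm

{\bf Theorem 1}. {\it Let $G$ be as in part {\rm (a)} of the Theorem. There
is a metric {\rm (2)}, with $a=0$ for large $|\eta|$, such that for all $u$
in a neighborhood of zero in ${\cal H}$ the metric $g_u$ is Ricci-flat, has
holonomy group $G$, and is not a plane wave.}

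\vskip0.2cm

The proof occupies the rest of the section. We work in the global isotropic
frame
$$
p=\partial_\xi,\qquad e_i=\partial_i-2A_i\partial_\xi,\qquad
q=\partial_\eta-f\partial_\xi,
$$
and put $b_i=\partial_if-2aA_i-2\partial_\eta A_i$. The equations (4) below
are known; see~[11].

\vskip0.2cm

{\bf Lemma 1}. {\it The nonzero covariant derivatives of the frame are
$$
\begin{gathered}
\nabla_{e_i}e_j=-F_{ij}p,\qquad \nabla_{e_i}q=F_{ij}e_j,\qquad
\nabla_qp=ap,\\
\nabla_qe_i=F_{ij}e_j+b_ip,\qquad \nabla_qq=-b_ie_i-aq.
\end{gathered} \eqno{(3)}
$$
The metric {\rm (2)} is Ricci-flat if and only if
$$
\partial_ia=\partial_kF_{ki},\qquad
\Delta h=4A_i\partial_ia+2(a+\partial_\eta)\Div A+F_{ij}F_{ij}. \eqno{(4)}
$$}

{\bf Proof}. The nonzero brackets are $[p,q]=-ap$, $[e_i,e_j]=-2F_{ij}p$ and
$[e_i,q]=-b_ip$. Hence the connection (3) is torsion-free, and it is clearly
metric. Its curvature is determined by
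$$
\begin{gathered}
R(e_k,q)p=(\partial_ka)p,\qquad
R(e_k,q)e_i=(\partial_kF_{ij})e_j+T_{ki}p,\\
R(p,q)e_i=(\partial_ia)p,\qquad R(e_k,e_l)e_i=(\partial_iF_{kl})p,\\
R(p,q)p=R(e_k,e_l)p=0,\qquad R(p,e_k)=0,
\end{gathered} \eqno{(5)}
$$
where
$$
T_{ki}=\partial_k\partial_if-2(A_k\partial_ia+A_i\partial_ka)
-(a+\partial_\eta)(\partial_kA_i+\partial_iA_k)-F_{kj}F_{ij}.
$$
The only components of the Ricci tensor that can be nonzero are
$\Ric(q,e_i)=\partial_ia-\partial_kF_{ki}$ and $\Ric(q,q)=-T_{kk}$. If the
first ones vanish, then $\Delta a=0$, and so $\Delta f=\Delta h$. This
gives~(4). \hfill$\square$

\medskip

Suppose that $A=0$ and $a=0$ on an open set. Then
$(\nabla_{e_l}R)(e_k,q)e_i=(\partial_l\partial_k\partial_ih)p$ there.
Moreover, wherever $\Hess h\neq0$, the line $\R p$ is the only null line in
the kernel of $R$. A plane wave satisfies $\nabla_XR=0$ for all $X$
orthogonal to its parallel null field. So if some third $x$-derivative of $h$
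is nonzero on this set, the metric is not a plane wave in any coordinates.

Let ${\cal P}({\bf h})$ be the space of linear maps $P:\R^n\to{\bf h}$
satisfying
$$
P(e_k)_{ij}+P(e_i)_{jk}+P(e_j)_{ki}=0. \eqno{(6)}
$$
These are the closed $2$-forms with linear coefficients and values in
${\bf h}$. Define $\Div P\in\R^n$ by $(\Div P)_i=P(e_k)_{ki}$, and let
${\cal P}_0({\bf h})\subset{\cal P}({\bf h})$ be the kernel of $\Div$. The
next lemma is essentially contained in~[5]. We prove it in the form that we
need.

\vskip0.2cm

{\bf Lemma 2}. {\it A special holonomy algebra ${\bf g}$ of a Ricci-flat
manifold is of Type~$1$ or~$2$. In Type~$1$ the values of the elements of
${\cal P}({\bf h})$ span ${\bf h}$, and
${\cal P}({\bf h})\neq{\cal P}_0({\bf h})$. In Type~$2$ the values of the
elements of ${\cal P}_0({\bf h})$ span ${\bf h}$.}

\vskip0.2cm

{\bf Proof}. By the Ambrose--Singer theorem, ${\bf g}$ is spanned by the
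values of Ricci-flat algebraic curvature tensors $R$ with values in
${\bf g}$. Take such a tensor. The symmetry in pairs gives $R(p,e_k)=0$. The
Bianchi identity then gives $R(e_k,e_l)p=0$, so that $R(p,q)$ has zero
orthogonal part. The scalar part of $R(p,q)$ equals $\Ric(q,p)=0$.

For $v\in\{e_1,\dots,e_n,q\}$ put $P^v(x)_{ij}=g(R(x,v)e_i,e_j)$. The Bianchi
identity shows that $P^v\in{\cal P}({\bf h})$, and by the above the values of
all these maps span ${\bf h}$. We have
$$
0=\Ric(v,e_i)=-(\Div P^v)_i+g(R(p,v)e_i,q).
$$
Thus $\Div P^{e_l}=0$, while $(\Div P^q)_i$ is the scalar part of
$R(e_i,q)$. So ${\bf g}$ annihilates $p$ exactly when all the maps $P^v$ lie
in ${\cal P}_0({\bf h})$. This proves the claims about Types 1 and~2.

Let $Z$ be central in ${\bf h}$ and $P\in{\cal P}({\bf h})$. Contracting (6)
with $Z_{ij}$ and using $ZP(e_i)=P(e_i)Z$, we get
$$
Z_{ij}P(e_k)_{ij}=2(Z\Div P)_k.
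$$
In Type 4 all $P^v$ have zero divergence, so $Z$ is orthogonal to ${\bf h}$.
Then the center is zero, a contradiction. In Type 3 the function $\phi$ is
the inner product with a central element. Hence $\Div P^q=2Z\Div P^q$ for a
skew-symmetric $Z$, which forces $\Div P^q=0$. Then ${\bf g}$ annihilates
$p$, again a contradiction. \hfill$\square$

\medskip

Now let ${\bf g}$ be the Lie algebra of $G$. Choose a basis $P_1,\dots,P_s$
of ${\cal P}({\bf h})$ in Type 1, and of ${\cal P}_0({\bf h})$ in Type 2.
Choose smooth functions $\chi_l(\eta)$ supported in
$(l-\frac12,l+\frac12)$ with $\chi_l(l)=1$. Put
$$
F=\sum_{l=1}^s\chi_l(\eta)P_l(x),\qquad A_j=\tfrac13x_iF_{ij},\qquad
a=\sum_{l=1}^s\chi_l(\eta)\langle\Div P_l,x\rangle.
$$
By (6) we have $\partial_iA_j-\partial_jA_i=F_{ij}$, and the first equation
in (4) holds.

The right-hand side of the second equation is a polynomial in $x$ of degree
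at most two which vanishes for $|\eta|<\frac12$. Apply to it a fixed linear
right inverse of $\Delta$ on polynomials, and add the harmonic polynomial
$$
h_0=x_1^2+\dots+x_{n-1}^2-(n-1)x_n^2+x_1^3-3x_1x_2^2.
$$
Call the result $h$. All the metrics $g_u$ are then Ricci-flat. For $u$ near
zero, $\Hess(h+u)$ is nondegenerate at the origin and
$\partial_1^3(h+u)\neq0$ there. In particular, $g_u$ is not a plane wave.

Let ${\bf hol}$ be the holonomy algebra of $g_u$ at the origin. By (3) the
connection form takes values in ${\bf g}$, so ${\bf hol}\subset{\bf g}$.
By (5) the operators $R(e_k,q)$ at the origin span ${\cal N}$. On the line
$x=0$, $\xi=0$ both $a$ and $F$ vanish, so parallel transport along it lies
in $\exp{\cal N}$. Transporting $R(e_k,q)$ from the point $\eta=l$, we find
that
$$
\bigl((\Div P_l)_k,\,-P_l(e_k),\,0\bigr)\in{\bf hol}.
$$
Thus the orthogonal part of ${\bf hol}$ is ${\bf h}$.

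\medskip
{\bf Type 1}. Some $\Div P_l$ is nonzero, so ${\bf hol}$ does not annihilate
$p$. It is special because it contains ${\cal N}$. Lemma 2, applied to $g_u$,
gives ${\bf hol}={\bf g}^{1,{\bf h}}$.

\medskip
{\bf Type 2}. Here ${\cal N}\subset{\bf hol}\subset{\bf g}^{2,{\bf h}}$, and
therefore ${\bf hol}={\bf g}^{2,{\bf h}}$.

\medskip
Since $\R^{n+2}$ is simply connected, the holonomy group is $G$. Theorem 1 is
proved.

\section{The Completeness of the Constructed Metrics}

Residual subsets of ${\cal H}$ are dense. So part (a) follows from Theorem 1
and the next result.

\vskip0.2cm

{\bf Theorem 2}. {\it Let $g$ be any metric {\rm (2)} with $n\geq2$ and with
$a=0$ for large $|\eta|$. Then $g_u$ is geodesically complete for all $u$ in
a residual subset of ${\cal H}$.}

\vskip0.2cm

{\bf Proof}. A dot denotes the derivative in an affine parameter. By (3), a
geodesic of $g_u$ satisfies $\ddot\eta=a\dot\eta^2$. Hence $\dot\eta$
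vanishes identically or nowhere. In the first case $\ddot x=0$ and
$\dot\xi+2A(\dot x)$ is constant, so the geodesic is complete.

In the second case take $\eta$ as the parameter and denote $d/d\eta$ by a
prime. Put $\sigma=g_u(\dot\gamma,\dot\gamma)/(2\dot\eta^2)$ and
$Y=\nabla h-2aA-2\partial_\eta A$. From (2) and (3),
$$
\begin{aligned}
x''&=\xi\nabla a+Y+\nabla u-ax'+2Fx',\\
\xi'&=\sigma-a\xi-h-u-2A(x')-\tfrac12|x'|^2,\\
\sigma'&=-2a\sigma.
\end{aligned} \eqno{(7)}
$$
Also $(\ln|\dot\eta|)'=a$, so $\dot\eta$ is locally constant for large
$|\eta|$. Therefore $g_u$ is complete if every solution of (7) exists for
all $\eta$.

For a positive integer $k$, consider the solutions of (7) which satisfy
$$
|x|,\ |x'|,\ |\xi|,\ |\sigma|\leq k\quad\text{at some }\eta_0\in[-k,k].
\eqno{(8)}
$$
Let ${\cal U}_k$ be the set of $u\in{\cal H}$ for which all of them exist on
$[-k,k]$. The initial data (8) form a compact set, so ${\cal U}_k$ is open by
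the continuous dependence of solutions on the equation. It remains to show
that ${\cal U}_k$ is dense.

A harmonic potential has no wells. However, a rapidly oscillating one pushes
particles, on average, towards the region where its gradient is small. This
is the principle of Kapitza's pendulum and of the Paul trap~[12]. We use it
to build a wall that is almost invisible from inside.

Fix $r>k$. For an integer $m\geq3$ and $j=2,\dots,n$ put
$$
z_j=x_1+ix_j,\qquad
W_j=\frac r{m+1}\operatorname{Re}\Bigl(\frac{z_j}r\Bigr)^{m+1},\qquad
S(x,\theta)=\sum_{j=2}^nW_j(x)\sin j\theta,
$$
$$
u_m(x,\eta)=m^3(\partial_\theta S)(x,m^3\eta).
$$
Then $u_m\in{\cal H}$. As $m\to\infty$, all derivatives of $u_m$ tend to zero
uniformly on $\{|x|\leq r/2\}$.

\vskip0.2cm

{\bf Lemma 3}. {\it $u_m\in{\cal U}_k$ for all sufficiently large $m$.}

\vskip0.2cm

{\bf Proof}. The mean of $\frac12|\nabla S|^2$ over $\theta$ is
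$$
\Phi(x)=\frac14\sum_{j=2}^n|\nabla W_j|^2
=\frac14\sum_{j=2}^n\Bigl|\frac{z_j}r\Bigr|^{2m}.
$$
Take a solution of (7), (8) with $u=u_m$. Along it put $\theta=m^3\eta$ and
$$
y=x'-\nabla S,\qquad \zeta=\xi+S,\qquad
E=\tfrac12|y|^2+\Phi,\qquad J=E-a\zeta.
$$
In these variables the terms containing $u_m$ cancel:
$$
\begin{aligned}
y'&=\xi\nabla a+Y-ax'+2Fx'-(\Hess S)x',\\
\zeta'&=\sigma-a\xi-h-2A(x')-\tfrac12|x'|^2+\langle\nabla S,x'\rangle.
\end{aligned} \eqno{(9)}
$$
It follows that
$$
J'=\Theta+\langle y,\,Y-ax'+2Fx'\rangle-\zeta\,\partial_\eta a-a\zeta',
\eqno{(10)}
$$
where
$$
\begin{aligned}
\Theta={}&\bigl\langle\nabla(\Phi-\tfrac12|\nabla S|^2),y\bigr\rangle
-\Hess S(y,y)\\
&+\langle\nabla\Phi-\zeta\nabla a,\nabla S\rangle
-S\langle\nabla a,y\rangle.
\end{aligned}
$$
The summand $-a\zeta$ in $J$ has removed the term
$\zeta\langle\nabla a,y\rangle$, which would spoil the linear estimate below.
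As a function of the independent variables $(x,y,\zeta,\eta,\theta)$,
$\Theta$ is $2\pi$-periodic in $\theta$ with zero mean.

Let $I\subset[-k,k]$ be the largest interval containing $\eta_0$ on which the
solution exists and
$$
|x|\leq2nr,\qquad\Bigl|\int_{\eta_0}^\eta\Theta\,d\eta\Bigr|\leq1.
\eqno{(11)}
$$
All constants below, including those in $O(\cdot)$, depend only on $g$, $k$
and $r$. They do not depend on $m$ or on the solution.

On $I$ the functions $a$, $h$, $A$ and their derivatives are bounded, and
hence so is $\sigma$. Since $|W_j|\leq|z_j|\,|\nabla W_j|$, we have
$S^2+|\nabla S|^2\leq C\Phi$ and $|x'|^2\leq CE$. Put $L=1+|J|+|\zeta|$. Then
$E\leq CL$, and (9), (10) give
$$
|\zeta'|\leq CL,\qquad |J'-\Theta|\leq CL.
$$
Also $L(\eta_0)\leq C$, because $|z_j|<r$ at $\eta_0$. By (11) and Gronwall's
inequality, $L\leq C_1$ and $E\leq C_1$ on $I$. In particular,
$|z_j/r|^{2m}\leq4C_1$. For large $m$ this implies $|z_j|\leq2r$, and so
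$$
|x|\leq2(n-1)r\quad\text{on }I. \eqno{(12)}
$$

The same bound shows that, along the solution, the derivatives of $W_j$ of
order $l=1,2,3$ are $O(m^{l-1})$. Hence $x'=O(1)$, $\zeta'=O(1)$ and
$y'=O(m)$. Let $\Psi=\int_0^\theta\Theta\,d\theta$, the other variables being
fixed. This function is periodic in $\theta$. Along the solution, $\Psi$,
$\Psi_y$, $\Psi_\zeta$ and $\Psi_\eta$ are $O(m)$, while $\Psi_x=O(m^2)$.
From
$$
m^3\Theta=\frac{d\Psi}{d\eta}
-\Psi_xx'-\Psi_yy'-\Psi_\zeta\zeta'-\Psi_\eta
$$
we obtain
$$
\int_{\eta_0}^\eta\Theta\,d\eta=O(1/m)\quad\text{on }I. \eqno{(13)}
$$
For large $m$, (12) and (13) strictly improve both inequalities in (11).
Moreover, $x,x',\xi,\sigma$ are bounded on $I$. Therefore $I=[-k,k]$.
\hfill$\square$

\medskip

Given $u\in{\cal H}$, apply Lemma 3 to $g_u$ in place of $g$. Choosing first
$r$ and then $m$ large, we find $u+u_m\in{\cal U}_k$ in any given
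neighborhood of $u$. Thus $\bigcap_k{\cal U}_k$ is residual, and Theorem 2 is
proved.

\section{Complete pp-Waves Independent of $\eta$}

Identify $\R^2$ with $\C$. Let ${\cal H}_0$ be the Fr\'echet space of
harmonic functions on $\C$, with the topology of locally uniform convergence.
For $h\in{\cal H}_0$ the system (7) reduces to quadratures and the equation
$$
z''=\nabla h(z). \eqno{(14)}
$$
The energy $E=\frac12|z'|^2-h(z)$ is conserved, so a bounded maximal solution
exists for all time. The polynomials form a meager subset of ${\cal H}_0$.
Hence part (b) is a consequence of the following statement.

\vskip0.2cm

{\bf Theorem 3}. {\it For all $h$ in a residual subset of ${\cal H}_0$, every
solution of {\rm (14)} is bounded.}

\vskip0.2cm

{\bf Proof}. By the maximum principle, all components of $\{h+E>0\}$ are
unbounded. So conservation of energy alone cannot confine a trajectory. We
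shall make every way out pass through a chamber in which no trajectory leads
from the entrance to the exit. The chamber is suggested by the unilluminable
room of L.~and R.~Penrose~[13]. It is obtained by the classical separation of
variables in elliptic coordinates.

The map $z=2\sqrt2\cosh(w/2)$, where $w=s+it$, is conformal and injective on
the half-strip $s>0$, $|t|<\pi$. We identify the half-strip with its image.
We have $|dz/dw|^2=\cosh s-\cos t$. Take $s_0>0$, put $c=\cosh s_0$, and
consider the harmonic function
$$
U_0=\sinh s_0\,\operatorname{Re}\coth\frac w2-c
=\frac{\lambda}{\cosh s-\cos t},\qquad
\lambda=c\cos t-\cosh(s-s_0).
$$
The set $\Pi=\{\lambda>0\}$ lies in $|t|<\pi/2$. In the $w$-plane it is a
convex oval with regular analytic boundary.

Let $p_s,p_t$ be the momenta conjugate to $s,t$. For any function $U$, the
solutions of $z''=\nabla U$ with $\frac12|z'|^2=U$ are, up to a change of
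time, the orbits of the Hamiltonian
$$
H_U=\tfrac12(p_s^2+p_t^2)-|dz/dw|^2\,U
$$
on the level $H_U=0$. Indeed, $H_U$ is the original Hamiltonian multiplied by
$|dz/dw|^2$. For $U=U_0$ the variables separate:
$$
H_{U_0}=I_1+I_2-(c-1),
$$
$$
I_1=\tfrac12p_s^2+\cosh(s-s_0)-1,\qquad I_2=\tfrac12p_t^2+c(1-\cos t).
$$

Let $T_1(I_1)$ and $T_2(I_2)$ be the periods of these two oscillators. For
$0<I_2<c-1$ the second is a pendulum with amplitude less than $\pi/2$. So
$\sqrt c\,T_2$ lies between two positive constants independent of $c$. On the
other hand, $T_1\to2\pi$ as $I_1\to0$, and $T_1\to0$ as $I_1\to\infty$. The
last claim follows from the bound
$T_1\leq8\operatorname{arcosh}(1+I_1)/\sqrt{2I_1}$, which holds by the
convexity of the potential. Consequently, for large $c$ the ratio
$$
T_1(I_1)/T_2(c-1-I_1),\qquad 0<I_1<c-1,
$$
is not constant. Fix such a $c$, and fix a value $I_1=\beta$ at which the
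ratio has nonzero derivative. Put
$$
{\mathbb T}=\{I_1=\beta,\ I_2=c-1-\beta\}.
$$

We use the following standard form of the Kolmogorov--Arnold--Moser theorem
([14]; [15, Section~6.3]). {\it Let ${\mathbb T}$ be a Liouville torus of an
analytic integrable Hamiltonian with two degrees of freedom. Suppose that its
frequencies are nonzero, and that their ratio has nonzero derivative across
the tori of the same energy. Then every neighborhood ${\cal V}$ of
${\mathbb T}$ contains a neighborhood ${\cal V}'$ of ${\mathbb T}$ with the
following property. For every smooth Hamiltonian sufficiently close to the
given one in $C^l({\cal V})$, where $l$ is a fixed finite order, the orbits
that meet ${\cal V}'$ stay in ${\cal V}$ forever.} (On each nearby energy
level these orbits are enclosed between two invariant tori.)

Our torus projects onto a rectangle $Q=\{|s-s_0|\leq s_*,\ |t|\leq t_*\}$.
Its four corners lie on $\partial\Pi$, and its other points lie in $\Pi$. Let
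$b=s_0+it_1$, where $c\cos t_1=1$, be the top point of $\partial\Pi$. Choose
$s_1$ and $t_2$ with $0<s_1<s_0-s_*$ and $t_*<t_2<t_1$. Define the chamber,
its exit and its entrance by
$$
\Omega=\Pi\cap\{s>s_1\},\qquad
\Gamma=\overline\Pi\cap\{s=s_1\},\qquad
\Gamma'=\overline\Pi\cap\{t=t_2\}.
$$
The sets $Q$, $\Gamma$, $\Gamma'$ are pairwise disjoint, and $\Gamma'$
separates $b$ from $\Gamma$ in $\overline\Omega$.

Take four small closed discs centered at the corners of $Q$ and disjoint from
$\Gamma\cup\Gamma'$. We require that each meet $\partial\Omega$ in a single
arc, and that the Schwarz reflection in this arc carry its outer part into
$\Omega\cap\{t<t_2\}$. Let $K$ be the union of these discs and
$\overline\Omega\cap\{t\leq t_2\}$. Then $Q$ lies in the interior of $K$, and
$b\notin K$.

\vskip0.2cm

{\bf Lemma 4}. {\it There is $\varepsilon_0>0$ with the following property.
If $U\in{\cal H}_0$ and $|U-U_0|<\varepsilon_0$ on $K$, then no solution of
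$z''=\nabla U$ with $\frac12|z'|^2=U$ passes from $\Gamma'$ to $\Gamma$
inside $K$.}

\vskip0.2cm

{\bf Proof}. Choose a neighborhood ${\cal V}$ of ${\mathbb T}$ whose
projection is relatively compact in the interior of $K$ and misses $\Gamma$.
By the interior estimates for harmonic functions,
$H_U-H_{U_0}=O(\varepsilon_0)$ in $C^l({\cal V})$. So the theorem just quoted
applies when $\varepsilon_0$ is small.

Suppose that such a solution exists. Along it
$I_1+I_2=c-1+O(\varepsilon_0)$. On $\Gamma'$ we have
$I_2\geq c(1-\cos t_2)>c-1-\beta$, and hence $I_1<\beta$ for small
$\varepsilon_0$. On $\Gamma$ we have $I_1\geq\cosh(s_1-s_0)-1>\beta$. So at
some intermediate moment $I_1=\beta$ and $I_2=c-1-\beta+O(\varepsilon_0)$.
For small $\varepsilon_0$ the orbit is then in ${\cal V}'$. It therefore stays
in ${\cal V}$ and cannot reach $\Gamma$. \hfill$\square$

\medskip

Let ${\cal G}_k$ be the set of $h\in{\cal H}_0$ for which all solutions of
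(14) with $|z(0)|\leq k$ and $|E|\leq k$ are bounded.

\vskip0.2cm

{\bf Lemma 5}. {\it The interior of ${\cal G}_k$ is dense in ${\cal H}_0$.}

\vskip0.2cm

{\bf Proof}. Take $h_*\in{\cal H}_0$, $r>2k$ and $0<\varepsilon<1$. We shall
find an interior point of ${\cal G}_k$ that differs from $h_*$ by less than
$3\varepsilon$ on $\{|z|\leq r/2\}$.

Let $B=\{|z|<r\}$, and let $\kappa(z,\zeta)=(r^2-|z|^2)/|z-\zeta|^2$ be its
Poisson kernel. Choose $C_0>k+1$ with $h_*+C_0>0$ on $\overline B$.
Approximating the Poisson integral by a Riemann sum, we get distinct points
$\zeta_1,\dots,\zeta_N\in\partial B$ and numbers $\mu_j>0$ with
$$
\Bigl|h_*+C_0-\sum_{j=1}^N\mu_j\kappa(\cdot,\zeta_j)\Bigr|<\varepsilon
\quad\text{on }\{|z|\leq r/2\}. \eqno{(15)}
$$

Take $N$ translates $\Omega_j$ of $\Omega$ in the $z$-plane. Denote the
corresponding translates of the other objects by $K_j$, $\Gamma_j$,
$\Gamma'_j$, $b_j$, $U_j$. Place them so that the sets
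$\overline\Omega_j\cup K_j$ and $\overline B$ are pairwise disjoint. Join
$\zeta_j$ to $b_j$ by pairwise disjoint smooth arcs which otherwise avoid
these sets and meet the boundaries transversally.

Thicken the arcs to narrow channels. The $j$th channel has two mouths, one on
$\partial B$ and one on $\partial\Omega_j$. We take them within distance
$\delta$ of $\zeta_j$ and $b_j$, respectively. The disc, the channels and the
chambers form a Jordan domain $D$. Adding the $4N$ small discs to
$\overline D$, we get a closed Jordan domain $D^+$.

Let $u_j$ solve the Dirichlet problem in $D$ with the continuous boundary
values $U_j$ on $\Gamma_j$ and $0$ elsewhere. Then $0<u_j\leq L$ in $D$,
where $L=\max_\Gamma U_0$. By reflection, $u_j$ extends to a function
continuous on $D^+$ and harmonic in its interior. We need three estimates as
$\delta\to0$.

First, on $\partial B$ the function $u_j$ vanishes outside the mouths. Hence
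$u_j(0)=O(\delta)$, and
$$
M_j=\mu_j/u_j(0)\to\infty. \eqno{(16)}
$$

Second, fix a small $\rho>0$ such that the discs $|z-\zeta_i|\leq2\rho$ are
disjoint. For small $\delta$ the arcs
$\Lambda_i=\overline B\cap\{|z-\zeta_i|=\rho\}$ are at distance at least
$\rho/2$ from all mouths on $\partial B$. The Poisson formula gives
$u_j\leq Cu_j(0)$ on $\Lambda_i$, with $C=4r^2/\rho^2$. The arc $\Lambda_i$
cuts off from $D$ a domain containing the $i$th channel and chamber. For
$i\neq j$ the function $u_j$ vanishes on the rest of the boundary of this
domain. By the maximum principle and reflection,
$$
|u_j|\leq Cu_j(0)\quad\text{on the $i$th channel and on }K_i,
\quad i\neq j. \eqno{(17)}
$$
So the probability measure on $\partial B$ with density proportional to $u_j$
has mass $O(\delta)$ outside the $j$th mouth. Therefore
$$
u_j/u_j(0)\to\kappa(\cdot,\zeta_j)\quad\text{uniformly on }\{|z|\leq r/2\}.
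\eqno{(18)}
$$

Third, on $\partial\Omega_j$ the difference $u_j-U_j$ vanishes outside the
mouth and lies in $[0,L]$ on it. Take $d>\operatorname{diam}\Omega$. The
maximum principle gives
$$
0\leq u_j-U_j\leq L\,\frac{\ln(d/|z-b_j|)}{\ln(d/\delta)}
\quad\text{in }\Omega_j.
$$
Both $u_j$ and $U_j$ are odd under the reflections, and $b_j\notin K_j$.
Hence
$$
u_j\to U_j\quad\text{uniformly on }K_j. \eqno{(19)}
$$

Put $v=\sum_jM_ju_j-C_0$. By (15)--(19) we can fix $\delta$ so small that
$|v-h_*|<2\varepsilon$ on $\{|z|\leq r/2\}$ and
$$
\Bigl|\frac v{M_j}-U_j\Bigr|+\frac{k+1}{M_j}<\varepsilon_0
\quad\text{on }K_j,\quad j=1,\dots,N. \eqno{(20)}
$$
By Walsh's theorem~[16], a function that is continuous on a closed Jordan
domain and harmonic inside is a uniform limit of harmonic polynomials. So the
open set
$$
{\cal O}=\{h\in{\cal H}_0:\ |h-v|<\varepsilon\text{ on }D^+\}
$$
is nonempty. It remains to check that ${\cal O}\subset{\cal G}_k$.

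Take $h\in{\cal O}$ and a solution of (14) with $|z(0)|\leq k$ and
$|E|\leq k$. Suppose that it reaches $\partial D$. By reversibility we may
assume that this happens at a positive time. Along the solution $h+E\geq0$,
whereas $h+E<1-C_0+k<0$ on $\partial D\setminus\bigcup_j\Gamma_j$. So the
first boundary point reached lies on some $\Gamma_j$. Between its last
previous visit to $\Gamma'_j$ and that moment, the solution stays in $K_j$.

After time is rescaled by the factor $\sqrt{M_j}$, the solution satisfies
$z''=\nabla U$ and $\frac12|z'|^2=U$ with $U=(h+E)/M_j$. By (20),
$|U-U_j|<\varepsilon_0$ on $K_j$. This contradicts Lemma 4. Hence the
solution remains in the bounded domain $D$. \hfill$\square$

\medskip

By Lemma 5 the set $\bigcap_k{\cal G}_k$ is residual. This proves Theorem 3,
and with it part (b).

\section{The Causality Properties of Ricci-Flat pp-Waves}

The metrics of~[4] are globally hyperbolic. A counterexample to the
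Ehlers--Kundt conjecture cannot have this property. The link between
superquadratic growth and causality violation goes back to~[17] and was used
in~[8] for $h$ independent of $\eta$. The following argument allows arbitrary
dependence on $\eta$ and does not assume completeness.

\vskip0.2cm

{\bf Theorem 4}. {\it A strongly causal Ricci-flat pp-wave {\rm (1)} on
$\R^{n+2}$ is a plane wave.}

\vskip0.2cm

{\bf Proof}. Otherwise $\partial_x^\nu h(0,\eta_0)\neq0$ for some $\eta_0$
and some multi-index $\nu$ with $|\nu|\geq3$. Take $\eta_1>\eta_0$ so close
to $\eta_0$ that this derivative keeps its sign on $[\eta_0,\eta_1]$. Take a
smooth $\varphi\geq0$ supported in $(\eta_0,\eta_1)$ with $\max\varphi=1$.
The function
$$
\bar h(y)=\int_{\eta_0}^{\eta_1}h(\varphi(\eta)y,\eta)\,d\eta
$$
is harmonic, and $\partial^\nu\bar h(0)\neq0$. By the one-sided Liouville
theorem it has no lower bound of the form $-C(1+|y|^2)$. Hence for some $y$
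with $|y|\geq1$ the path $x=\varphi(\eta)y$ satisfies
$$
\int_{\eta_0}^{\eta_1}\bigl(\tfrac12|x'|^2+h\bigr)\,d\eta
=-\tau(\eta_1-\eta_0),\qquad\tau>0.
$$
Define $\xi$ by $\xi'=-\frac12|x'|^2-h-\tau$ and $\xi(\eta_0)=0$. The
resulting curve is timelike. It joins the points $\eta=\eta_0$ and
$\eta=\eta_1$ of the line $x=0$, $\xi=0$, and it leaves the region $|x|<1$.
Since $\eta_1$ can be arbitrarily close to $\eta_0$, strong causality fails.
\hfill$\square$

\end{document}
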